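\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\leq{\leqslant}
\def\geq{\geqslant}
\def\lra{\longrightarrow}
\def\epsilon{\varepsilon}
\def\F{\mathbb{F}}
\def\Fc{\bar{\F}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\G{\mathbb{G}}
\def\EE{\mathbb{E}}
\def\Enr{E^{\mathrm{nr}}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cL{\mathcal{L}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\ba{\mathbf{a}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Pic}{Pic}
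\DeclareMathOperator{\pic}{pic}
\DeclareMathOperator{\Et}{Et}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\holim}{holim}

\begin{document}
\title{Lubin-Tate spectra as Galois closures of telescopic spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 55P43; Secondary 55N22, 55P60, 13B05}
\keywords{Galois extensions, Galois closure, Lubin-Tate spectra,
telescopic localization}

\begin{abstract}
Let $\Enr_n$ be the Lubin-Tate spectrum of height $n$ over $\Fc_p$.
For every prime and every $\pi$-finite group $G$, we show that
$K(n)$-localization does not change the space of faithful $G$-Galois
extensions of a $T(n)$-local commutative $S$-algebra. The higher Galois
theory of the $T(n)$-local sphere is therefore that of the extended
Morava stabilizer group, which answers a question of Keidar. We also
prove that the finite Galois extensions of the $T(n)$-local sphere have
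colimit $\Enr_n$, as announced by Burklund, Clausen and Levy. Thus
$\Enr_n$ is the Galois closure of the $T(n)$-local sphere, with higher
Galois groups allowed.
\end{abstract}

\maketitle

\section{Introduction}

Fix a prime $p$ and a height $n\geq1$. Deforming the Honda formal group
law over $\Fc_p$ gives a commutative $S$-algebra $\Enr_n$ with
\[
\pi_*(\Enr_n)=W\Fc_p[[u_1,\ldots,u_{n-1}]][u^{\pm1}],
\]
on which the profinite group $\G=\mathbb{S}_n\rtimes\widehat{\Z}$ acts.
Building on work of Devinatz and Hopkins~\cite{DH},
Rognes~\cite[section~5.4]{Ro} showed that this action makes $\Enr_n$ a
pro-Galois extension of $L_{K(n)}S$, and he conjectured that it is a
separable closure. Baker and Richter~\cite{BR} proved the conjecture for
odd $p$, and Mathew~\cite{Ma} proved it for all $p$.

This theorem has since been extended in two directions. First, one can
allow Galois groups which are \emph{$\pi$-finite}, meaning that they
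have finitely many non-trivial homotopy groups, each of them finite.
Keidar~\cite{K3} has shown that $\Enr_n$ is still the Galois closure of
$L_{K(n)}S$ in this setting. Second, one can replace $K(n)$ by the
telescope $T(n)$, which defines a different localization when
$n\geq2$~\cite{BHLS}. Carmeli, Schlank and Yanovski~\cite{CSY2} lifted
the finite abelian Galois extensions of $L_{K(n)}S$ to $L_{T(n)}S$, and
Keidar~\cite{K1} lifted some non-abelian ones. Burklund, Clausen and Levy
have announced that all finite Galois extensions lift uniquely and that
the resulting separable closure is $\Enr_n$;
see~\cite[section~1.3]{K3}. Keidar's argument for higher groups rests on
hyperdescent along $\Enr_n$, which fails $T(n)$-locally. He asks whether
his theorem nevertheless holds for $L_{T(n)}S$~\cite[question~1.13]{K3}.

Our main result shows that it does. We write $\Gal_G(R)$ for the space of
faithful $T(n)$-local $G$-Galois extensions of $R$. We call a
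$\pi$-finite group $G$ \emph{admissible} if $\pi_jG$ is a $p$-group for
$j\geq1$ and is trivial for $j>n$.

\begin{thm}\label{thm:main}
Let $p$ be any prime, let $n\geq1$, and let $G$ be a $\pi$-finite group.
\begin{itemize}
\item[(a)]
For every $T(n)$-local commutative $S$-algebra $R$, localization induces
an equivalence
\[
\Gal_G(R)\simeq\Gal_G(L_{K(n)}R).
\]
\item[(b)]
If $G$ is admissible, then
\[
\Gal_G(L_{T(n)}S)\simeq\colim_U\Map(B(\G/U),BG),
\]
where $U$ runs over the open normal subgroups of $\G$.
\item[(c)]
The finite Galois extensions $A_U$ of $L_{T(n)}S$ which correspond to the
quotients $\G/U$ have $T(n)$-local colimit $\Enr_n$.
\end{itemize}
Hence $\Enr_n$ is the Galois closure of the $T(n)$-local sphere.
\end{thm}

In the terminology of~\cite{K3}, the admissible groups are the ones seen
by the Galois anima, and~(b) says that the Galois anima of the
$T(n)$-local category is $B\G$. In particular, every faithful Galois
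extension of $L_{T(n)}S$ with admissible group becomes trivial over a
finite Galois extension.

The new assertions are~(a) for higher groups and its consequence~(b).
Part~(c) and the case of~(b) in which $G$ is finite are the statements
announced by Burklund, Clausen and Levy. We know of no written proof, so
we give one; we have not seen their argument and claim no priority for
these statements. We prove nothing about groups which are not
$\pi$-finite, or about the categorified closure property
in~\cite[conjecture~1.4]{K3}.

In Section~\ref{sec:descent} we construct descendable $\EE_k$-rings
whose colimit does not distinguish $T(n)$-localization from
$K(n)$-localization. This gives a substitute for hyperdescent which
applies to invariants with truncated values, and
Section~\ref{sec:invariance} deduces~(a) and~(b) from it. Part~(c) needs
a further result, proved in Section~\ref{sec:thom}: for large $j$, the
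classes $v_{j+1},\ldots,v_{j+n}$ exist modulo $(p,\ldots,v_{n-1})$ in the
homotopy of the Thom spectrum $X(p^j)$. In Section~\ref{sec:closure} we
use these classes to cut out finite \'etale algebras.

We work with $\infty$-categories, and all ring spectra are $p$-local.
Let $G$ act on a $T(n)$-local commutative $R$-algebra $B$, and write
$\otimes$ for the $T(n)$-local smash product over $R$.
Following~\cite{Ro}, we call $B$ a \emph{faithful $G$-Galois extension}
of $R$ if the following hold.
\begin{itemize}
\item
The map $i\colon R\lra B^{hG}$ is an equivalence.
\item
The map $h\colon B\otimes B\lra F(G_+,B)$ is an equivalence.
\item
The functor $B\otimes-$ is conservative on $T(n)$-local $R$-modules.
\end{itemize}
The symbol $\wedge$ always denotes the unlocalized smash product.

\section{The spectrum $\Enr_n$ and the telescope}\label{sec:background}

We collect the facts from chromatic homotopy theory that we use.

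\medskip
\noindent
\textbf{Notation}.
Put $E=\Enr_n$, $L=L_{K(n)}$ and $I_i=(p,v_1,\ldots,v_{i-1})$. Let $K$ be
the residue field of $E$, an associative $E$-algebra with
$\pi_*K=\Fc_p[u^{\pm1}]$.

\medskip
Each $E^{hU}$ is a $K(n)$-local $\G/U$-Galois extension of $LS$, and
$E\simeq L(\colim_UE^{hU})$ by~\cite[section~5.4]{Ro}.

Let $J$ be the fibre of $L_n^fS\lra L_nS$. Both localizations are
smashing, and $J\wedge MU\simeq*$~\cite[chapter~7]{Ra2}. If $X$ is
$T(n)$-local and $F$ is finite of type $n$, there is a fibre sequence
\begin{equation}\label{eq:J}
J\wedge F\wedge X\lra F\wedge X\lra F\wedge LX.
\end{equation}
It follows that $T(n)$-local modules over a $K(n)$-local ring are
$K(n)$-local. So $\Gal_G(LR)$ is the space of faithful $K(n)$-local
$G$-Galois extensions of $LR$.

For every $k$, Burklund~\cite{Bu} constructs an $\EE_k$-ring structure on
some generalized Moore spectrum $Z_0$ of type $n$. Take $k\geq2$ and put
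$T=L_n^fZ_0$. Then $MU_*T=v_n^{-1}MU_*/I$ for an invariant ideal $I$ with
radical $I_n$. We call a spectrum \emph{torsion} if it lies in the thick
subcategory generated by the spectra $T\wedge X$. Torsion spectra are
$T(n)$-local and are $K(i)$-acyclic for $i\neq n$. Every module over a
torsion ring is torsion.

An $R$-module is \emph{small} if it lies in the thick subcategory
generated by $R\wedge T$, that is, if it is compact among $T(n)$-local
$R$-modules. A \emph{small spectrum} is a small $S$-module. These notions
do not depend on the choice of $Z_0$.

\begin{lem}\label{lem:nil}
Let $W$ be a small module over an associative $S$-algebra $R$.
\begin{itemize}
\item[(a)]
An endomorphism of $W$ with $K(n)$-acyclic telescope is nilpotent. In
particular, $W$ is trivial if it is $K(n)$-acyclic.
\item[(b)]
$W$ lies in the thick subcategory generated by $W\wedge T$.
\item[(c)]
Every non-trivial small spectrum has the Bousfield class of $T$.
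\end{itemize}
\end{lem}
\begin{proof}
We use the nilpotence and thick subcategory theorems~\cite{DHS,HS}.
In~(a), the telescope of $f$ on the torsion ring $F_R(W,W)$ is
$F_R(W,f^{-1}W)$. This lies in the thick subcategory generated by
$f^{-1}W$, so it is $K(n)$-acyclic and $f$ is nilpotent. The sphere is
$T(n)$-locally a filtered colimit of finite spectra $F$ of type $n$.
Hence $W$ is a retract of some $W\wedge F$, which gives~(b). If $W$ is a
non-trivial small spectrum, the map to $S$ from the fibre of
$S\lra F(W,W)$ is zero in $K(n)$-homology. It is therefore smash
nilpotent after smashing with $T$, which gives~(c).
\end{proof}

For a bounded below spectrum $X$, define a filtered spectrum $\Gamma X$
by
\[
\Gamma^wX=\Tot\tau_{\geq w}(X\wedge MU^{\wedge\bullet+1}).
\]
Its underlying spectrum is $X$. The functor $\Gamma$ is lax symmetric
monoidal, and it preserves cofibre sequences which give short exact
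sequences in $MU$-homology. The image of $\pi_a\Gamma^wX$ in $\pi_aX$
consists of the classes of Adams-Novikov filtration at least $w-a$;
see~\cite{Le}. Moreover, $\pi_a\Gamma^wX=0$ if the Adams-Novikov groups
$\mathrm{E}_2^{s,a+s}(X)$ vanish for all $s\geq w-a$.

\begin{lem}\label{lem:line}
For every $\epsilon>0$ there are a non-trivial finite spectrum $N$ with
even cells and a constant $c$ such that $\pi_a\Gamma^w(N\wedge DN)=0$
whenever $w-a>\epsilon a+c$.
\end{lem}
\begin{proof}
This is the vanishing line theorem of J.~Smith. His
construction~\cite[appendix~C]{Ra2}, applied to a large complex
projective space, gives an $N$ whose Margolis homology vanishes for any
prescribed finite set of the operations $P^s_t$, doubled if $p=2$.
By~\cite{MW} and the algebraic Novikov spectral
sequence~\cite[section~4.4]{Ra1}, the $\mathrm{E}_2$-term for
$N\wedge DN$ then has a vanishing line of slope as small as we please.
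\end{proof}

\section{Some results on Galois theory}\label{sec:galois}

For a $T(n)$-local $\EE_k$-ring $R$, let $\cD_R$ be the
$\EE_{k-1}$-monoidal category of $T(n)$-local left $R$-modules. Let $\cD$
be the category of $T(n)$-local spectra. We quote three results of
Keidar.

\begin{thm}\label{thm:keidar}
Let $G$ be a $\pi$-finite group and $R$ a $T(n)$-local commutative
$S$-algebra.
\begin{itemize}
\item[(a)]
\cite[theorem~2.37]{K2} The space $\Gal_G(R)$ is naturally equivalent to
the space of colimit preserving symmetric monoidal functors
$\Fun(BG,\cD)\lra\cD_R$.
\item[(b)]
\cite[theorem~D]{K3} If $R$ is an algebra over the cyclotomic extension
$L_{T(n)}S[\omega_p^{(n)}]$, there is a natural equivalence
$\Gal_{B^nC_p}(R)\simeq\Map(H\F_p,\pic\cD_R)$.
\item[(c)]
\cite[theorems~A and~B]{K3} If $G$ is admissible, then
$\Gal_G(LS)\simeq\colim_U\Map(B(\G/U),BG)$.
\end{itemize}
\end{thm}

In~(b), $\pic$ denotes the Picard spectrum. The cyclotomic extension is a
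faithful finite Galois extension~\cite{CSY2}, and it carries the
$(\F_p,n)$-orientation which Keidar requires~\cite{BCSY}.

Part~(a) has two formal consequences. The functor $\Fun(-,\cD)$ turns
pullbacks of spaces into pushouts of presentably symmetric monoidal
categories. So a fibre sequence $BG'\to BG\to BG''$ gives a fibre
sequence
\begin{equation}\label{eq:fibre}
\Gal_{G'}(R)\lra\Gal_G(R)\lra\Gal_{G''}(R)
\end{equation}
over the trivial extension. Also, $\Gal_G$ satisfies descent along any
dualizable faithful algebra, because module categories do. This applies
to faithful Galois extensions, which are
dualizable~\cite[proposition~6.2.1]{Ro}.

We call $G$ \emph{invariant} if $\Gal_G(R)\lra\Gal_G(LR)$ is an
equivalence for every $R$.

\begin{lem}\label{lem:ext}
Let $BG'\to BG\to BG''$ be a fibre sequence. If $G'$ and $G''$ are
invariant, then so is $G$.
\end{lem}
\begin{proof}
It suffices to compare the fibres over a point $B\in\Gal_{G''}(R)$ and
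over its image $LB$. By descent along $R\lra B$ and $LR\lra LB$, we may
replace $R$ by the algebras $R'=B^{\otimes s}$ with $s\geq1$. The
extension $B$ is trivial over $R'$. By~\eqref{eq:fibre}, the map of
fibres is then $\Gal_{G'}(R')\lra\Gal_{G'}(LR')$, which is an
equivalence.
\end{proof}

For finite groups we need a version of Galois theory over $\EE_k$-rings.
Let $k\geq4$, so that the homotopy category of $\cD_R$ is symmetric
monoidal. We call an associative algebra $B$ in $\cD_R$ \emph{\'etale} if
it is dualizable, homotopy commutative and separable. The last condition
means that the multiplication $B^e=B\otimes B^{\mathrm{op}}\lra B$ has a
bimodule section. Let $\Et(R)$ be the space of \'etale algebras. The
proof of~(c) below adapts an argument of To\"en~\cite{To}.

\begin{lem}\label{lem:etale}
The functor $\Et$ has the following properties.
\begin{itemize}
\item[(a)]
The space $\Et(R)$ is $1$-truncated.
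\item[(b)]
If $R\lra R^\bullet$ induces an equivalence
$\cD_R\simeq\Tot\cD_{R^\bullet}$, then $\Et(R)\simeq\Tot\Et(R^\bullet)$.
\item[(c)]
If $R$ is the colimit of a sequence of torsion $\EE_k$-rings $R_j$, then
$\Et(R)\simeq\colim_j\Et(R_j)$.
\end{itemize}
\end{lem}
\begin{proof}
Consider the maps
\[
F_{B^e}(B,B^e)\lra F_{B^e}(B,B)\lra B.
\]
If $B$ is \'etale, it is the factor of $B^e$ defined by a central
idempotent, and both maps are equivalences. Conversely, if both are
equivalences, the first provides a bimodule section and the second
identifies $B$ with its centre. In the situation of~(b), these spectra
are the totalizations of the corresponding spectra over $R^\bullet$.
Dualizability is also detected over $R^\bullet$, so~(b) follows.

The space of algebra maps $B\lra C$ is the space of $B$-$C$-bimodules
together with an identification of the underlying right $C$-module with
$C$. Its loop space at the identity of $B$ is the fibre of
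$\Aut_{B^e}(B)\lra\Aut_B(B)$. This is contractible if $B$ is \'etale,
which proves~(a).

Over a torsion ring every module is $T(n)$-local, and the dualizable
modules are the perfect ones. The category of perfect modules commutes
with filtered colimits of rings. If $B$ is \'etale, any $B$-$C$-bimodule
$M$ is a retract of $B\otimes M$. Hence $M$ is perfect as a bimodule
exactly when it is perfect over $C$. Our description of algebra maps now
shows that $B$ is a compact algebra. So the map in~(c) is an inclusion of
components.

Let $B$ be \'etale over $R$. Being compact, it is induced from a compact
algebra $B_j$ over some $R_j$. The fibre of $B_j^e\lra B_j$ corepresents
derivations, so it is a perfect bimodule. After increasing $j$, the
bimodule section therefore descends and $B_j$ is separable. Increasing
$j$ again, choose a perfect $R_j$-module $N_j$ which induces $B$,
together with an action of $B_j$ which induces the action of $B$ on
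itself. As a retract of $B_j\otimes N_j$, the module $N_j$ is perfect
over $B_j$. Thus $N_j\simeq B_j$ for large $j$, and $B_j$ is dualizable.
Finally, homotopy commutativity is an equation between maps of perfect
modules, so it also holds for large $j$.
\end{proof}

\section{Descendable ring spectra}\label{sec:descent}

A ring spectrum $Q$ is \emph{descendable}~\cite{Ma} if $S$ lies in the
thick subcategory generated by the spectra $Q\wedge X$. Let $V_d$ be the
fibre of the map $S\lra MU^{(2d)}$ to the $2d$-skeleton, and put
$V_\infty=\colim_dV_d$. Let $Q(k,d)$ be the free $\EE_k$-ring on the
pointed spectrum $S/V_d^{\wedge(k+1)}$, the cofibre of
$V_d^{\wedge(k+1)}\lra S$. The next proof borrows from
Burklund~\cite{Bu} the idea of playing Adams filtration against the
dimension of configuration spaces.

\begin{prop}\label{prop:Q}
The ring $Q(k,d)$ is descendable for all $k,d\geq1$.
\end{prop}
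\begin{proof}
Put $q=k+1$ and $m=2dq+k$. We work with modules over $\Gamma S$ in
filtered spectra. A cell is a free module on one generator of dimension
$a$ and weight $w$, and we call $w-a$ its \emph{excess}. The fibre
$\widetilde{V}$ of $\Gamma S\lra\Gamma MU^{(2d)}$ has finitely many
cells, each of excess $1$ and of dimension less than $2d$.

Let $\widetilde{Q}$ be the free $\EE_k$-algebra on the pointed module
$\Gamma S/\widetilde{V}^{\wedge q}$. Its underlying spectrum is $Q(k,d)$.
It has an exhaustive filtration which starts with $\Gamma S$ and has
quotients
\[
\cC_k(r)_+\wedge_{\Sigma_r}(\Sigma\widetilde{V}^{\wedge q})^{\wedge r},
\qquad r\geq1.
\]
The little cubes space $\cC_k(r)$ is equivalent to a finite free
$\Sigma_r$-complex of dimension $(k-1)(r-1)$. So the cells of the $r$-th
quotient have dimension at most $rm$ and excess at least
\[
r(q-1)-(k-1)(r-1)\geq r.
\]
Let $\widetilde{W}$ be the fibre of $\Gamma S\lra\widetilde{Q}$. Then
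every $a$-dimensional cell of $\widetilde{W}^{\wedge t}$ has excess at
least $t+a/m$.

Choose $N$ and $c$ as in Lemma~\ref{lem:line} with $\epsilon=1/m$, and
let $t>c$. The spectrum of maps from any cell of
$\widetilde{W}^{\wedge t}$ to $\Gamma(N\wedge DN)$ has no homotopy in
degrees $\leq0$. Hence every map
$\widetilde{W}^{\wedge t}\lra\Gamma(N\wedge DN)$ is null. On underlying
spectra this shows that $W^{\wedge t}\wedge N\lra N$ is null. So $N$ is a
retract of $(S/W^{\wedge t})\wedge N$, which is built from finitely many
spectra $Q(k,d)\wedge X$. Since $N$ has type $0$, the thick subcategory
which it generates contains $S$.
\end{proof}

\begin{prop}\label{prop:principle}
Let $\cF$ be a functor from $T(n)$-local $\EE_k$-rings to $m$-truncated
spaces, for some fixed $k$ and $m$. Assume that
\begin{itemize}
\item[(i)]
$\cF(R)\simeq\Tot\cF(R^\bullet)$ whenever $R\lra R^\bullet$ induces an
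equivalence $\cD_R\simeq\Tot\cD_{R^\bullet}$;
\item[(ii)]
$\cF$ preserves colimits of sequences of torsion rings.
\end{itemize}
Then $\cF(R)\lra\cF(LR)$ is an equivalence for every $R$.
\end{prop}
\begin{proof}
Choose $Z_0$ to be an $\EE_{k+1}$-ring, and put
\[
Z_d=Z_0\wedge Q(k+1,1)\wedge\cdots\wedge Q(k+1,d),
\qquad Z_\infty=\colim_dZ_d.
\]
These are $\EE_{k+1}$-rings, so $R\wedge Z_d^{\wedge\bullet+1}$ is a
cosimplicial torsion $\EE_k$-ring.

Let $d$ be finite. By Proposition~\ref{prop:Q}, $Z_0$ lies in the thick
ideal generated by $Z_d$. Hence $Z_d\wedge-$ is conservative on $\cD_R$.
If $M^\bullet$ is a cosimplicial object of $\cD_R$ which splits after
smashing with $Z_d$, then the $\Tot$-tower of $Z_0\wedge M^\bullet$ is
pro-constant. As $Z_0$ is finite, it follows that $Z_d\wedge-$ preserves
the totalization of $M^\bullet$. By the descent form of the Barr-Beck
theorem~\cite[corollary~4.7.5.3]{HA},
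\[
\cD_R\simeq\Tot\cD_{R\wedge Z_d^{\wedge\bullet+1}}.
\]
Totalization of $m$-truncated spaces commutes with filtered colimits.
So~(i) and~(ii) give
\[
\cF(R)\simeq\Tot\cF(R\wedge Z_\infty^{\wedge\bullet+1}),
\]
and the same holds for $LR$.

It remains to show that $R\wedge Z_\infty\lra LR\wedge Z_\infty$ is an
equivalence. By~\eqref{eq:J}, it suffices to show that
$J\wedge Z_\infty\simeq*$. The map
\[
J\wedge V_\infty^{\wedge(k+2)}\wedge Z_\infty\lra J\wedge Z_\infty
\]
is an equivalence because $J\wedge MU\simeq*$. It is also zero on
homotopy groups, because $V_d^{\wedge(k+2)}\wedge Z_\infty\lra Z_\infty$
is null for every finite $d$.
\end{proof}

\section{Galois groups with finite homotopy groups}\label{sec:invariance}

We apply Proposition~\ref{prop:principle} twice, once to \'etale algebras
and once to Picard spaces.

\begin{prop}\label{prop:finite}
Every finite group is invariant.
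\end{prop}
\begin{proof}
Lemma~\ref{lem:etale} and Proposition~\ref{prop:principle} give
$\Et(R)\simeq\Et(LR)$. Let $R$ be commutative. By a theorem of
Ramzi~\cite[theorem~B]{Rz}, a homotopy commutative separable algebra in
$\cD_R$ has a contractible space of commutative refinements. So $\Et(R)$
is the space of dualizable separable commutative $R$-algebras. Finite
Galois extensions are of this kind~\cite[sections~6.2 and~9.1]{Ro}.

Let $G$ act on $B\in\Et(R)$. The vanishing of $T(n)$-local Tate
constructions~\cite{Ku} identifies $B^{hG}$ with $B_{hG}$ in $\cD_R$. It
follows that $B^{hG}$ is dualizable and that its formation commutes with
$L$. It also follows that $B$ is faithful if $R\simeq B^{hG}$. Thus
$\Gal_G(R)$ consists of those components of $\Map(BG,\Et(R))$ on which
the maps $i$ and $h$ are equivalences. These are maps between dualizable
modules. Smashing their cofibres with $T$ and using
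Lemma~\ref{lem:nil}(a), we see that they are equivalences exactly when
they become so after applying $L$.
\end{proof}

\begin{prop}\label{prop:top}
The group $B^nC_p$ is invariant.
\end{prop}
\begin{proof}
Choose a finite spectrum $F$ of type $n+1$ with its lowest homology in
degree $0$. For large $m$ there is an $(m-1)$-connected finite complex
$F'$, which we take to be a suspension, with
$\Sigma^\infty F'\simeq\Sigma^mF$. For a $T(n)$-local $\EE_{m+1}$-ring
$R$, put
\[
\cF(R)=\Map_*(F',B^m\Pic\cD_R).
\]
This is a loop space, and
\[
\Omega^{m+2}\cF(R)\simeq\Map_*(F',\Omega^{\infty+1}R)\simeq*
\]
because $F$ is $T(n)$-acyclic. So $\cF$ has $(m+1)$-truncated values.

The functor $\Pic$ preserves limits of monoidal categories. The functor
$\Map_*(F',B^m(-))$ preserves limits of grouplike $\EE_m$-spaces, because
$F'$ is $(m-1)$-connected. This gives condition~(i) of
Proposition~\ref{prop:principle}. Over a torsion ring invertible modules
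are perfect, and $F'$ is finite, so~(ii) holds as well. Hence
$\cF(R)\simeq\cF(LR)$.

If $R$ is commutative, then $\cF(R)=\Map(F,\pic\cD_R)$. So the map of
function spectra
\[
F(F,\pic\cD_R)\lra F(F,\pic\cD_{LR})
\]
is an equivalence on connective covers. Therefore $\pic\cD_R$ and
$\pic\cD_{LR}$ receive the same space of maps from $H\F_p\wedge F$, and
hence from its retract $H\F_p$. By Theorem~\ref{thm:keidar}(b), this
proves the claim for algebras over $L_{T(n)}S[\omega_p^{(n)}]$. The
general case follows by descent along this extension.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a) and (b)]
By~\eqref{eq:fibre} and Proposition~\ref{prop:top}, the groups $B^jC_p$
with $1\leq j\leq n$ are invariant, since
$\Gal_{B^jC_p}=\Omega^{n-j}\Gal_{B^nC_p}$. Suppose that $G=B^jC_p$ with
$j>n$, or that $G=B^jC_\ell$ with $j\geq1$ and $\ell$ a prime other than
$p$. Then $\Sigma^\infty_+G\lra S$ is a $T(n)$-equivalence~\cite{CSY1}.
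So $\Fun(BG,\cD)\simeq\cD$, and $\Gal_G(R)$ is contractible for all $R$.
The Postnikov tower exhibits any $\pi$-finite group as an iterated
extension of these groups and a finite group. Part~(a) now follows from
Proposition~\ref{prop:finite} and Lemma~\ref{lem:ext}. Part~(b) follows
from~(a) and Theorem~\ref{thm:keidar}(c).
\end{proof}

By Lemma~\ref{lem:nil}(a), $L_{T(n)}S$ has no non-trivial idempotents. So
its Galois anima is connected and is determined by~(b).

\section{Calculations with Thom spectra}\label{sec:thom}

Let $X(m)$ be the Thom spectrum of $\Omega SU(m)\lra\Omega SU\simeq BU$.
It is an $\EE_2$-ring with $MU_*X(m)=MU_*[b_1,\ldots,b_{m-1}]$, and
$\pi_aX(m)=\pi_aMU$ for $a\leq2m-2$.

\medskip
\noindent
\textbf{Notation}.
Put $X_j=X(p^j)$ and $X_j'=X(p^{j+1}-1)$. We write $Y_j$ for the ring
spectrum called $T(j)$ in~\cite[section~6.5]{Ra1}, and we put
$P(i)=BP/I_i$. A map between spectra under $S$ is called \emph{unital} if
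it respects the maps from $S$.

\medskip
Quillen's idempotent restricts to each $X(m)$. This gives maps of
homotopy commutative ring spectra $Y_j\to X_j\to X_j'\to Y_j$ whose
composite is the identity, compatible up to homotopy as $j$ varies. We
have $BP_*Y_j=BP_*[t_1,\ldots,t_j]$ and $\colim_jY_j=BP$. The formula for
the right unit~\cite[section~4.3]{Ra1} shows that, for $i,l\geq1$,
\begin{equation}\label{eq:eta}
\eta_R(v_{i+l})-v_it_l^{p^i}+v_i^{p^l}t_l\in BP_*[t_1,\ldots,t_{l-1}]
\pmod{I_i}.
\end{equation}

\begin{thm}\label{thm:classes}
There is a finite spectrum $M$, with a unital map to $P(n)$, which has
the following property. For every sufficiently large $k$ there is a
polynomial generator $w_k\in BP_{2p^k-2}$ such that
$1\wedge w_k\in\pi_*(M\wedge BP)$ lifts to $\pi_*(M\wedge Y_{k-n})$.
\end{thm}

This is an analogue of the existence of $v_{n+1},\ldots,v_{2n}$ on the
spectrum $y(n)$ studied by Mahowald, Ravenel and Shick~\cite{MRS}. We
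obtain $w_{k+1}$ from $w_k$ by a power operation, and show that the
operation raises the filtration of the obstruction to lifting.

For a free $C_p$-complex $\mathcal{X}$, write
$D_{\mathcal{X}}W=\mathcal{X}_+\wedge_{C_p}W^{\wedge p}$. Let $\cE$ be
the join of the unit sphere $S^{p-2}$ in the reduced real regular
representation with a $(p-1)$-dimensional free model of $\cC_2(p)$. It is
connected, free and of dimension $2p-2$. It is the union of two halves
$\cA\simeq S^{p-2}$ and $\cB\simeq\cC_2(p)$.

A configuration of $p$ points in $\mathbb{R}^3$ either has non-constant
height or projects injectively to the plane. This gives an equivariant
map $\cC_3(p)\lra\cE$. Let $x$ be the Euler class of the standard
character of $C_p$. By F.~Cohen's calculation for
$\cC_3(p)$~\cite[chapter~III]{CLM}, the class
$x^{p-1}\in H^{2p-2}(\cE/C_p;\F_p)$ is non-zero.

Let $\Theta_j\subset D_{\cE}X_j$ be the union of $D_{\cB}X_j$ with the
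part in which at least one smash factor lies in $X_{j-1}$. Thus
$\Theta_j\subset D_{\cE}X_j\subset\Theta_{j+1}$.

\begin{lem}\label{lem:theta}
For large $j$, the maps $\Theta_j\lra MU$ given by the
$\EE_\infty$-structure of $MU$ lift to a map of sequences
$\Theta_j\lra X_j'$.
\end{lem}
\begin{proof}
The Thom spectrum functor is symmetric monoidal and preserves colimits.
So it suffices to prove the statement with $\Omega_a=\Omega SU(a)$ in
place of $X(a)$. The infinite loop structure on $\Omega_\infty$ is given
by the spaces $\cL$ of linear isometric embeddings.

For $\ba=(a_1,\ldots,a_p)$ and $b\leq\infty$, let $\cP(\ba;b)$ be the
double mapping cylinder of
\[
\cL\bigl(\textstyle\bigoplus_i\C^{a_i},\C^b\bigr)\longleftarrow
\cC_2(p)\times\cL\bigl(\bigoplus_i\C^{a_i},\C^b\bigr)\lra
\cC_2(p)\times\prod_i\cL(\C^{a_i},\C^b).
\]
This space parametrizes maps $\prod_i\Omega_{a_i}\lra\Omega_b$, naturally
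and equivariantly. At the left end, push the loops forward along the
isometries and multiply them pointwise; they commute because the images
are orthogonal. At the right end, also shrink the $i$-th loop onto the
horizontal extent of the $i$-th square, and order the factors by the
heights of the centres of the squares. This is continuous, since squares
with centres at the same height give loops with disjoint supports. Along
the cylinder, undo the shrinking. The connectivity of Stiefel manifolds
shows that $\cP(\ba;b)$ is at least $(2(b-\sum a_i)-1)$-connected, and is
contractible for $b=\infty$.

For $I\subset\{1,\ldots,p\}$, let $\ba_I$ have entries $p^{j-1}$ on $I$
and $p^j$ elsewhere. For $b\geq p^j$, the standard inclusions define
equivariant maps
\[
\cB\lra\cP(\ba_\emptyset;b)\lra\holim_{I\neq\emptyset}\cP(\ba_I;b).
\]
Let $\cO_j(b)$ be the space of equivariant extensions of the composite
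over $\cE$. A point of $\cO_j(b)$ determines a map from the space level
version of $\Theta_j$ to $\Omega_b$. This construction is compatible with
the maps $\cO_{j+1}(b)\to\cO_j(b)\to\cO_j(b+1)$.

Put $b_j=p^{j+1}-1$. If $b\geq b_j$ and $I\neq\emptyset$, then $b$
exceeds the sum of the entries of $\ba_I$ by at least $p^j-p^{j-1}-1$.
The dimensions of $\cE$ and of the indexing poset do not depend on $j$,
so $\cO_j(b)$ is non-empty and connected for large $j$. Choose points
$o_j\in\cO_j(b_j)$, and paths from $o_j$ to $o_{j+1}$ in
$\cO_j(b_{j+1})$. These give a map of sequences. The spaces
$\cO_j(\infty)$ and $\cP(\infty,\ldots,\infty;\infty)$ are contractible,
so its composite with the maps to $\Omega_\infty$ is homotopic to the
structure map.
\end{proof}

Next we treat the coefficients. Since $BP$ is an $\EE_4$-ring~\cite{BM}
and each $BP/v_l$ is an associative $BP$-algebra~\cite{HW}, the spectra
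$BP=P(0)\to P(1)\to\cdots$ form a tower of associative algebras. For
$i\geq1$ the fibre of $P(i)\lra H\F_p$ is $(2p^i-3)$-connected. Let $H_l$
be the $(2p^l-1)$-skeleton of a minimal cell structure on $H\F_p$. Put
\[
M_i=H_0\wedge\cdots\wedge H_{i-1},
\]
so that $M_0=S$ and $M_1=S/p$.

\begin{lem}\label{lem:mu}
There are unital maps
\[
\iota\colon M_i\to P(i),\quad
\sigma\colon P(i)\to BP\wedge M_i,\quad
\mu\colon(D_{\cE}M_i,D_{\cA}M_i)\to(P(i+1),P(i)),
\]
each compatible up to homotopy with increasing $i$. The map $\sigma$ is
$BP$-linear. For $i=0$, the map $\mu$ collapses $\cE/C_p$ to a point and
then applies the unit.
\end{lem}
\begin{proof}
For dimension reasons, $H_l\lra H\F_p$ lifts to $P(l+1)$, and $v_l$
vanishes in $\pi_*(BP\wedge H_l)$. Taking products over $l<i$ of the maps
$H_l\to P(l+1)$ and $BP/v_l\to BP\wedge H_l$ gives $\iota$ and $\sigma$.

The $\EE_\infty$-structure of $H\F_p$ gives a map
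$D_{\cE}H_l\lra H\F_p$. Up to equivalence, $D_{\cA}H_l$ has dimension at
most
\[
p-2+p(2p^l-1)=2p^{l+1}-2,
\]
and $D_{\cE}H_l$ has dimension at most $2p^{l+1}+p-2\leq2p^{l+2}-2$. So
this map lifts to a map of pairs
\[
(D_{\cE}H_l,D_{\cA}H_l)\lra(P(l+2),P(l+1))
\]
extending the prescribed map on $D_{\cE}S$. Use the diagonal of $\cE$ to
multiply these maps over $l<i$.
\end{proof}

Let $N$ be the $(2p-2)$-skeleton of $H\F_p$; it maps unitally to $P(1)$.
For $i\leq n+1$ choose nested finite subcomplexes $P_i\subset P(i)$ which
carry the maps $\iota$ and $\mu$, and their compatibility homotopies, for
$i\leq n$. By finiteness, the composites
\[
N\wedge P_i\lra P(1)\wedge P(i)\lra P(i)\xrightarrow{\ \sigma\ }
BP\wedge M_i\qquad(1\leq i\leq n+1)
\]
factor compatibly through $Y_{j_0}\wedge M_i$ for some $j_0$. From now on
$j$ is large. Using $X_j'\lra Y_j$ and the product on $Y_j$, we obtain
maps
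\[
\rho\colon N\wedge P_i\wedge X_j'\lra M_i\wedge Y_j
\qquad(1\leq i\leq n+1),
\]
compatible up to homotopy in $i$ and $j$.

Define the homotopy pushout
\[
U_{i,j}=N\wedge\bigl(P_i\wedge X_{j+1}'\cup_{P_i\wedge X_j'}
P_{i+1}\wedge X_j'\bigr).
\]
For $i\leq n$, the diagonal of $\cE$ and Lemmas~\ref{lem:theta}
and~\ref{lem:mu} give a map
\begin{equation}\label{eq:op}
N\wedge D_{\cE}(M_i\wedge X_j)\lra U_{i,j}.
\end{equation}
It sends the part over $\cA$ to the first piece and the part over $\cB$
to the second. It is natural in $i$ and $j$ up to homotopy.

For each $d$, choose
$\kappa\in\pi_{2pd+2p-2}(N\wedge D_{\cE}S^{2d})$ lifting a mod $p$
homology class which pairs non-trivially with $x^{p-1}$ times the Thom
class. Such a lift exists for dimension reasons. Given
$z\in\pi_{2d}(M_i\wedge Y_j)$, let $\widetilde{\delta}z\in\pi_*U_{i,j}$
be the image of $\kappa$ under the extended power of $z$
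and~\eqref{eq:op}. Mapping it to $N\wedge P_{i+1}\wedge X_{j+1}'$ and
applying $\rho$ defines
\[
\delta z\in\pi_{2pd+2p-2}(M_{i+1}\wedge Y_{j+1}).
\]
Let $\epsilon(z)$ denote the image of $z$ in
$\pi_{2d}(M_{i+1}\wedge Y_j/Y_{j-1})$. Part~(b) of the next lemma is an
estimate of the kind introduced by Bruner~\cite{BMMS}. Filtration always
means Adams-Novikov filtration.

\begin{lem}\label{lem:delta}
Let $i<n$ and $z\in\pi_{2d}(M_i\wedge Y_j)$.
\begin{itemize}
\item[(a)]
Suppose that $z$ and $\bar z\in\pi_{2d}(M_{i+1}\wedge Y_{j-1})$ have the
same image in $\pi_*(M_{i+1}\wedge Y_j)$. Then some class in
$\pi_*(M_{i+1}\wedge Y_j)$ maps both to
$\delta z\in\pi_*(M_{i+1}\wedge Y_{j+1})$ and to
$\delta\bar z\in\pi_*(M_{i+2}\wedge Y_j)$.
\item[(b)]
If $\epsilon(z)$ has filtration at least $s\geq2$, then the image of
$\delta z$ in $\pi_*(M_{i+1}\wedge Y_{j+1}/Y_j)$ has filtration at least
$s+1$.
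\item[(c)]
If $i=0$ and $z\in\pi_{2p^j-2}Y_j$ is a polynomial generator of $BP_*$,
then $\delta z\in BP_{2p^{j+1}-2}/p$ is a polynomial generator.
\end{itemize}
\end{lem}
\begin{proof}
(a)
By naturality, $\widetilde{\delta}z$ and $\widetilde{\delta}\bar z$ have
the same image in $\pi_*U_{i+1,j}$. The map $U_{i,j}\to U_{i+1,j}$
factors through the piece $N\wedge P_{i+1}\wedge X_{j+1}'$. The map
$U_{i+1,j-1}\to U_{i+1,j}$ factors through the other piece
$N\wedge P_{i+2}\wedge X_j'$. By the Mayer-Vietoris sequence, the two
classes in these pieces come from one class in
$\pi_*(N\wedge P_{i+1}\wedge X_j')$. Apply $\rho$ to it.

(b)
Put $W=M_{i+1}\wedge X_j/X_{j-1}$. Map $\widetilde{\delta}z$ to
$U_{i+1,j}$ and collapse the piece $N\wedge P_{i+2}\wedge X_j'$. By
naturality and the definition of $\Theta_j$, the result is the image of
$\kappa$ under a composite
\[
N\wedge D_{\cE}S^{2d}\lra N\wedge(D_{\cE}W/D_{\cB}W)\lra
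N\wedge P_{i+1}\wedge X_{j+1}'/X_j'.
\]
The first map is the extended power of the image of $\epsilon(z)$ in
$\pi_{2d}W$. That class lifts to a cosimplicial map
$S^{2d}\lra\tau_{\geq2d+s}(W\wedge MU^{\wedge\bullet+1})$. Form extended
powers over $MU^{\wedge\bullet+1}$ in each cosimplicial degree. Since
$\cE/\cB$ is connected, the relative extended power of the target is
$(p(2d+s)+1)$-connective. So the image of $\kappa$ lifts to
$\Gamma^{p(2d+s)+1}$, and its filtration is at least
\[
p(2d+s)+1-(2pd+2p-2)=p(s-2)+3\geq s+1.
\]
Now apply the map of cofibres induced by $\rho$.

(c)
Regard $z$ as an element of $MU_*$, and write its total power operation
in $MU^*(BC_p)$ as $\sum_ac_ax^a$. By construction, $\delta z$ is a
non-zero scalar multiple of the image of $c_{p-1}$ in $BP_*/p$, modulo
decomposables. We detect this class in
\[
\Lambda=\F_p[e,x]/(e^2,x^p).
\]
Map $MU_*\to BP_*\to\F_p[e]/(e^2)$ by sending $v_{j+1}$ to $e$ and the
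other generators to zero. The resulting formal group law $F$ is additive
modulo $e$, and $[p]_F(y)=ey^{p^{j+1}}$. The transfer ideal, generated by
$[p](x)/x$, maps to zero in $\Lambda$.

By Quillen's formulas~\cite{Qu}, the total power operation therefore
gives a ring map $\psi\colon MU_*\lra\Lambda$. It classifies a formal
group law $F'$ for which
\[
g(y)=\prod_{a=0}^{p-1}(y+_F[a]x)\equiv y^p-x^{p-1}y\pmod{e}
\]
is a homomorphism $F\lra F'$. Hence
\[
[p]_{F'}(g(y))=g(ey^{p^{j+1}})=-ex^{p-1}y^{p^{j+1}}
=-ex^{p-1}g(y)^{p^j},
\]
so $[p]_{F'}(y)=-ex^{p-1}y^{p^j}$. For degree reasons $\psi$ sends
elements of positive degree to multiples of $e$, so it kills
decomposables. Modulo decomposables, $z$ is a unit multiple of the
coefficient of $y^{p^j}$ in the universal $p$-series. Thus $\psi(z)$ is a
non-zero multiple of $ex^{p-1}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classes}]
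A \emph{chain} of level $k$ and length $i\leq n$ is a sequence
\[
z_a\in\pi_{2p^k-2}(M_a\wedge Y_{k-a}),\qquad0\leq a\leq i,
\]
such that $z_0$ is a polynomial generator of $BP_*$, and $z_a$ and
$z_{a+1}$ have the same image in $\pi_*(M_{a+1}\wedge Y_{k-a})$. Each
$z_a$ then maps to $1\wedge z_0\in\pi_*(M_a\wedge BP)$. Taking $M=M_n$,
it suffices to find chains of length $n$ at all large levels.

For large $k$, a chain of level $k$ yields a chain of level $k+1$ of the
same length. Let $z_0'$ be an integral lift of $\delta z_0$, and obtain
$z_{a+1}'$ by applying Lemma~\ref{lem:delta}(a) to $z_a$ and $z_{a+1}$.
Then $z_a'$ maps to $\delta z_a$ for every $a\leq i$, and so does
$z_{a+1}'$ for $a<i$. By Lemma~\ref{lem:delta}(c), $z_0'$ is a generator.

Chains of length $0$ exist at every level. Suppose that we have a chain
of length $i<n$ at a large level $k$, and put $j=k-i$. It extends to a
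chain of length $i+1$ if $\epsilon(z_i)=0$. The ideal $I_{i+1}$
annihilates the unit in $BP_*M_{i+1}$. By~\eqref{eq:eta}, $\eta_R(z_0)$
lies in $BP_*[t_1,\ldots,t_{j-1}]$ modulo $I_{i+1}$. So $\epsilon(z_i)$
has trivial Hurewicz image, and its filtration is at least $1$.

The maps $\iota$ and $\rho$ give compatible self maps of the spectra
$M_a\wedge Y_l$, for $1\leq a\leq n$ and large $l$, which restrict to the
inclusion on $Y_l$. They carry our chain to another chain with the same
$z_0$. They are zero on $BP$-homology in odd degrees, because $BP_*P(a)$
is concentrated in even degrees. The $\Ext^1$-group in an even stem
depends only on the odd part of the comodule. So we may assume that
$\epsilon(z_i)$ has filtration at least $2$. By
Lemma~\ref{lem:delta}(b), each passage to the next level now raises this
filtration.

On the other hand, change of rings to $BP_*[t_{l+1},t_{l+2},\ldots]$
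shows that $\mathrm{E}_2^{s,t}(M_{i+1}\wedge Y_l)=0$ for
$t<s(2p^{l+1}-2)$. The long exact sequence gives
\[
\mathrm{E}_2^{s,t}(M_{i+1}\wedge Y_j/Y_{j-1})=0
\qquad\text{for }t<s(2p^j-2).
\]
So a non-zero class in stem $2p^k-2$ has filtration at most
$(2p^k-2)/(2p^{k-i}-3)$, which is bounded independently of $k$. Hence
$\epsilon(z_i)$ vanishes after finitely many steps. We obtain a chain of
length $i+1$ at some level, and therefore at all higher levels. Induction
on $i$ completes the proof.
\end{proof}

\section{The Galois closure}\label{sec:closure}

We begin with a variant of the $F$-isomorphism theorems of Hopkins and
Smith~\cite{HS}.

\begin{lem}\label{lem:power}
Let $B$ be a homotopy associative and commutative ring spectrum in which
$p$ is nilpotent. If $y\in MU_*B$ is a primitive class of even degree,
then some $p$-power of $y$ is in the image of the Hurewicz map.
\end{lem}
\begin{proof}
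Let $Q$ be an $\EE_2$-ring. In the spectral sequence of
$B\wedge Q^{\wedge\bullet+1}$, an even class in $\mathrm{E}_2^0$ is
central. By the Leibniz rule, a suitable $p$-power of it survives to any
given page.

Apply this with $Q=MU$. After replacing $y$ by a power, we may lift it to
$B\wedge S/V_\infty^{\wedge6}$, and hence to $B\wedge S/V_d^{\wedge6}$
for some $d$. Now take $Q=Q(2,d)$. The map $S/V_d^{\wedge3}\lra MU$
extends to a ring map $Q\lra MU$, so $y$ lifts to a class
$y'\in\pi_*(B\wedge Q)$.

The two maps $S/V_d^{\wedge3}\lra Q\wedge Q$ differ by a map out of
$\Sigma V_d^{\wedge3}$. They agree on $S/V_d^{\wedge6}$, because
$V_d^{\wedge3}\to S\to Q$ is null. So $y'$ lies in $\mathrm{E}_2^0$ for
$Q$. By Proposition~\ref{prop:Q}, a class in $\mathrm{E}_2^0$ which
survives to a sufficiently late page comes from $\pi_*B$. This applies to
a power of $y'$.
\end{proof}

If $i+1$ is not a power of $p$, let $y_i\in MU_{2i}$ be a polynomial
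generator and put $e_i=1$. If $i=p^l-1$, let $y_i$ be the image in $MU_*$
of a polynomial generator of $BP_*$ of degree $2p^{n+l}-2$, and put
$e_i=p^n$. Let $\bar y_i$ be $\eta_R(y_i)$ modulo $I_n$.

By~\eqref{eq:eta}, $\bar y_i$ lies in $MU_*X(i+1)/I_n$. It is a
polynomial of degree $e_i$ in $b_i$, whose leading coefficient and
derivative become units when $v_n$ is inverted. It is supported on the
$2ie_i$-skeleton; for $i=p^l-1$ this holds because all its coefficients
have degree at least $2p^n-2$. In particular, the $\bar y_i$ with $i<m$
form a regular sequence in $K(n)_*X(m)$, and the quotient is a non-zero
finite \'etale $K(n)_*$-algebra. All the classes by which we multiply
below come from $MU$-homology, so they are central even when $p=2$.

\begin{lem}\label{lem:small}
A small $X(m)$-module with finite dimensional $K(n)$-homology is a small
spectrum.
\end{lem}
\begin{proof}
By induction it suffices to show that such a module $W$ over $X=X(m+1)$
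is small over $X(m)$. Multiply $\bar y_m^{p^n-1}$ by a power of $v_n$ to
obtain a class of degree $0$. Its action on $K(n)_*W$ satisfies a monic
polynomial of positive degree over $\F_p$. Evaluating this polynomial
gives a primitive class in $v_n^{-1}MU_*(X^{(2mD)})/I_n$, for some
$D>0$. This class annihilates $K(n)_*W$, and its coefficient of $b_m^D$
is a unit.

Since $X$ has even cells, cellular approximation makes
$\bigvee_dX^{(2d)}\wedge T$ a homotopy associative and commutative ring
spectrum. The ideal $I_n$ acts nilpotently on $MU_*T$, so a $p$-power of
our class lifts to a primitive in the $MU$-homology of this ring. By
Lemma~\ref{lem:power}, after increasing $D$ we obtain
$g\in\pi_0(X^{(2mD)}\wedge T)$ whose $K(n)$-Hurewicz image has the same
two properties.

As a left $X(m)$-module, $X$ has one cell in each dimension $2mj$. Let
$F_j$ be its $2mj$-skeleton. By cellular approximation, right
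multiplication by $g$ on $X\wedge T$ sends $F_j\wedge T$ to
$F_{j+D}\wedge T$. The induced maps on successive quotients are
$K(n)$-equivalences of small $X(m)$-modules, so they are equivalences by
Lemma~\ref{lem:nil}(a). Hence the cofibre $(X\wedge T)/g$ is equivalent
to $F_{D-1}\wedge T$, which is small over $X(m)$.

Again by Lemma~\ref{lem:nil}(a), $g$ acts nilpotently on
$W\wedge T=W\wedge_X(X\wedge T)$. So $W\wedge T$ lies in the thick
subcategory generated by $(X\wedge T)/g$. By Lemma~\ref{lem:nil}(b), so
does $W$.
\end{proof}

\begin{lem}\label{lem:ring}
Let $M$ be a finite spectrum with a unital map to $P(n)$. Then there is a
unital map from $M$ to a non-trivial associative $S$-algebra $R$ which is
a small spectrum.
\end{lem}
\begin{proof}
The $MU$-algebra $MU/I_n$ receives a unital map from $P(n)$. So the map
$MU/I_n\lra M\wedge MU/I_n$ has an $MU$-linear retraction. These modules
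are perfect. Hence, for large $m$, the Koszul module $\bar X=X(m)/I_n$ is
defined and $\bar X\lra M\wedge\bar X$ has an $X(m)$-linear retraction.

By Lemma~\ref{lem:power}, for each $i<m$ some
$g_i\in\pi_*(X(m)\wedge T)$ has a power of $\bar y_i$ as its Hurewicz
image modulo $I_n$. Let $F$ be the smash product over $X(m)$ of $\bar X$
with all the modules $(X(m)\wedge T)/g_i$. Its $K(n)$-homology is finite
dimensional and non-zero, so $F$ is a non-trivial small spectrum by
Lemma~\ref{lem:small}. The map $F\lra M\wedge F$ has a retraction, and we
take $R$ to be the endomorphism ring spectrum of $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(c)]
Choose a cofinal sequence of open normal subgroups $U\subset\G$. By
Proposition~\ref{prop:finite}, each $E^{hU}$ lifts uniquely to a Galois
extension $A_U$ of $L_{T(n)}S$. For $U'\subset U$, uniqueness identifies
$A_U$ with $(A_{U'})^{h(U/U')}$. Let $A$ be the $T(n)$-local colimit of
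the $A_U$. Then $LA\simeq E$, and we must show that $A\lra E$ is an
equivalence. Note that $E\wedge_AW\simeq L_nW$ for a torsion $A$-module
$W$. So $W$ is $K(n)$-acyclic exactly when $K\wedge_AW\simeq*$.

Take $M$ from Theorem~\ref{thm:classes} and $R$ from
Lemma~\ref{lem:ring}. Let $k$ be large, and put $X=X(p^k)$ and
$r=p^k-1$. For a suitable choice of generators, each
$y_i\wedge1\in\pi_*(MU\wedge R)$ with $i\leq r$ lifts to a class
$f_i\in\pi_*(X\wedge R)$. Indeed, if $i=p^l-1$ with $k-n<l\leq k$, this
is Theorem~\ref{thm:classes}. In every other case $y_i$ already lies in
$\pi_*X$.

Let $W$ be the smash product over $X$ of the modules $(X\wedge R)/f_i$.
It comes with a map $X\wedge R^{\wedge r}\lra W$. By regularity,
\[
K_*W\cong\Lambda\otimes_{K_*}K_*(R^{\wedge r}),
\qquad\Lambda=K_*X/(\bar y_1,\ldots,\bar y_r).
\]
So $W$ is a small spectrum by Lemma~\ref{lem:small}. The algebra
$\Lambda$ is finite \'etale over $\Fc_p[u^{\pm1}]$, so it is a product of
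copies of $K_*$. Choose $y\in E_0X$ mapping to a primitive idempotent
$e\in\Lambda$.

By~\eqref{eq:J}, the map $A\wedge X\wedge T\lra E\wedge X\wedge T$ is an
$MU$-equivalence. The Hurewicz map of its target is injective, since $E$
is complex orientable. So Lemma~\ref{lem:power} lifts a $p$-power of $y$
to $\pi_0(A\wedge X\wedge T)$. The lift acts on the small $A$-module
$A\wedge W\wedge T$ by an endomorphism $\gamma$, which becomes
multiplication by $e$ after applying $K\wedge_A-$. By
Lemma~\ref{lem:nil}(a), $\gamma^2-\gamma$ is nilpotent. So some
polynomial in $\gamma$ is an idempotent lifting $e$. Let $W'$ be the
corresponding summand.

The composite
\[
A\wedge R^{\wedge r}\wedge T\lra A\wedge X\wedge R^{\wedge r}\wedge T
\lra A\wedge W\wedge T\lra W'
\]
is a map of small $A$-modules which becomes an equivalence after applying
$K\wedge_A-$. By Lemma~\ref{lem:nil}(a), it is an equivalence. Since $R$
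is a retract of $R^{\wedge r}$, it follows that
\[
A\wedge R\wedge T\lra A\wedge R\wedge T\wedge X(p^k)
\]
has a retraction for every large $k$. Smash with $J$ and let $k$ tend to
infinity. We find that $\pi_*(J\wedge A\wedge R\wedge T)$ injects into
\[
\pi_*(J\wedge A\wedge R\wedge T\wedge MU)=0.
\]
By Lemma~\ref{lem:nil}(c), $J\wedge A\wedge T\simeq*$. So
by~\eqref{eq:J}, the map $A\lra LA\simeq E$ is an equivalence.
\end{proof}

\end{document}
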